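\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kt}{\mathfrak{t}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\res}{\mathrm{res}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{subsection}

\begin{document}

\title[Regularity of eta functions]{On the regularity of eta functions for compact group actions and Riemannian foliations}
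\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a self-adjoint transversally elliptic operator on a closed manifold with an arbitrary action of a compact Lie group. We prove that the eta function of each isotypic component is holomorphic at the origin. This extends the theorem of Atiyah-Patodi-Singer and Gilkey to singular quotients, and it applies to the basic Dirac operator of any Riemannian foliation of a closed manifold. The residue is identified with the logarithmic term of a semiclassical determinant. That term depends only on a class in odd equivariant $K$-theory, and it can be transported to a linear representation, where the relevant $K$-group is torsion.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $M$ be a closed Riemannian manifold of dimension $n$, and let $E\to M$ be a Hermitian vector bundle. Let $D$ be a self-adjoint elliptic classical pseudodifferential operator of order $r>0$ acting on $C^\infty(M,E)$. Its eta function $\sum_{\lambda\neq0}\mathrm{sgn}(\lambda)|\lambda|^{-s}$, a sum over the eigenvalues, was introduced by Atiyah, Patodi and Singer \cite{APS1}. The symbolic calculus continues it meromorphically to $\C$, but allows a pole at $s=0$. The residue there is the integral of a local density, which need not vanish \cite{Gi1}. Nevertheless the integral is always zero. This was proved by Atiyah, Patodi and Singer \cite{APS3} for odd $n$ and by Gilkey \cite{Gi2} for even $n$. It is the reason why the eta invariant can be defined as a value. Wodzicki \cite{Wo} recast the result as the vanishing of the noncommutative residue of a projection.

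Now let a compact Lie group $G$, with Lie algebra $\g$, act on $M$ and $E$ preserving the metrics. We do not assume that $G$ is connected, and we put no condition on the stabilizers. Let $\mu:T^*M\to\g^*$ be the moment map, $\langle\mu(\xi),X\rangle=\xi(X_M)$. Put
\begin{equation}
Z_G(M)=\mu^{-1}(0)\subset T^*M .
\end{equation}
This is in general a singular space. A $G$-invariant operator $D$ is transversally elliptic if its principal symbol is invertible on $Z_G(M)$ outside the zero section \cite{At74}. Invariant elliptic operators are examples.

Assume that $D$ is transversally elliptic and formally self-adjoint. If $(V_\rho,\rho)$ is an irreducible representation of $G$, then $D$ induces an operator $D_\rho$ with discrete spectrum on $(L^2(M,E)\otimes V_\rho^*)^G$. For $\Re(s)>n/r$, set
\begin{equation}\label{eq:eta}
\eta_\rho(D,s)=\sum_{\lambda\in\mathrm{Sp}(D_\rho)\setminus\{0\}}\mathrm{sgn}(\lambda)|\lambda|^{-s},
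\end{equation}
where the eigenvalues are repeated according to their multiplicities.

The question studied here is whether \eqref{eq:eta} is regular at the origin. Our first result answers it in general.

\begin{theorem}\label{thm:main}
Let $D$ be a $G$-invariant, formally self-adjoint, transversally elliptic classical pseudodifferential operator of order $r>0$. For every irreducible representation $\rho$ of $G$, the function $\eta_\rho(D,s)$ extends meromorphically to $\C$. Its poles are simple and lie in $\{j/r: j\in\Z,\ j\leq n\}$. Moreover, $\eta_\rho(D,s)$ is holomorphic at $s=0$.
\end{theorem}

\begin{corollary}\label{cor:fol}
Let $D_b$ be a basic Dirac operator of a Riemannian foliation on a closed manifold. Then the eta function of $D_b$, acting on basic sections, is meromorphic on $\C$ with simple poles, and it is holomorphic at $s=0$.
\end{corollary}

In Corollary \ref{cor:fol}, the codimension may have either parity, and the dimension of the leaf closures may vary.

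Let us compare these statements with earlier work. Donnelly \cite{Do} introduced the eta function twisted by a single element $g\in G$, and Zhang \cite{Zh} proved its regularity for Dirac operators in odd dimensions. When $G$ is finite, \eqref{eq:eta} is a finite linear combination of such functions. When $\dim G>0$, one has to integrate over $G$. The expansions for individual elements are not uniform in $g$, because the fixed point sets jump.

For the integrated heat trace, Br\"uning and Heintze \cite{BH} obtained an expansion in powers of $t$ and of $\log t$. The singularities of $Z_G(M)$ are also the main difficulty in Ramacher's equivariant Weyl law \cite{Ra}. The functions \eqref{eq:eta} appear in the equivariant and basic index theorems of Br\"uning, Kamber and Richardson \cite{BKR1,BKR2}. An expansion of Br\"uning-Heintze type continues them meromorphically, but by itself it does not exclude poles at the origin, even multiple ones. To our knowledge, the regularity for a general operator and a general action was open.

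Theorem \ref{thm:main} follows from an extension of Wodzicki's theorem, which we now state. Put $\cH=L^2(M,E)^G$, and let $dg$ be the Haar measure of mass $1$. If $A$ is an invariant trace class operator, set
\begin{equation}
\Tr_G[A]=\Tr[A|_{\cH}]=\int_G\Tr[gA]\,dg .
\end{equation}
Fix an invariant unitary connection on $E$, and put $\Delta=1+\nabla^*\nabla$.

\begin{theorem}\label{thm:res}
\begin{enumerate}
\item Let $A(s)$, $s\in\C$, be a holomorphic family of invariant classical pseudodifferential operators of order $0$. Then $\Tr_G[A(s)\Delta^{-s/2}]$ extends meromorphically to $\C$, with at most simple poles at the integers $j\leq n$. Its residue at $0$ depends only on $A(0)$, and is denoted by $\res_G(A(0))$.
\item Let $\Pi$ be an invariant classical pseudodifferential operator of order $0$. Assume that $\Pi^2=\Pi$ on $\cH$, and that the principal symbol of $\Pi$ is idempotent on $Z_G(M)$ outside the zero section. Then
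\begin{equation}
\res_G(\Pi)=0 .
\end{equation}
\end{enumerate}
\end{theorem}

We next describe the method. We never compute the contributions of the singular orbits to $\res_G(\Pi)$. Instead we pass to operators depending on a parameter $h\in(0,1]$. Let $\cA^G(M,E)$ be the algebra of invariant semiclassical operators with compactly supported symbols, defined in Section \ref{sec:alg}. We call $U=1+A$, with $A\in\cA^G(M,E)$, \emph{admissible} if its principal symbol is invertible on $Z_G(M)$. Then $U_h$ is invertible on $\cH$ for small $h$, and we will see that
\begin{equation}\label{eq:det}
h\frac{\partial}{\partial h}\log\det\big(U_h|_{\cH}\big)\sim\sum_{j\geq-n}c_jh^j,\qquad h\to0 .
\end{equation}
Put $R(U)=c_0$. This is the coefficient of $\log h$ in $\log\det(U_h|_\cH)$.

\begin{theorem}\label{thm:R}
If $M$ is closed, then $R(U)=0$ for every admissible $U$.
\end{theorem}

The proof of Theorem \ref{thm:R} has three steps.
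\begin{enumerate}
\item[1.] We show that $\Tr_G[A_h]$ has an expansion in integer powers of $h$. After a reduction to a torus, the contribution of a neighborhood of a group element becomes a contribution of the identity on its fixed point set. The latter is an elementary integral over an orthant.
\item[2.] It follows that $R(U)$ depends only on the class of the symbol in $K^1_G(Z_G(M))$. We check that $R$ is compatible with quotients by free actions and with multiplication by the Bott element.
\item[3.] We use these operations to replace $G$ by a unitary group and $M$ by a representation $V$. The group $K^1_G(Z_G(V))$ is then torsion, so that $R$ vanishes.
\end{enumerate}
To obtain Theorem \ref{thm:res}, we attach to $\Pi$ an admissible $U$ with $R(U)=2\pi i\,\res_G(\Pi)$.

Steps 2 and 3 are modelled on the embedding proof of the index theorem by Atiyah and Singer \cite{AS}, in the form that Atiyah gave it for transversally elliptic operators \cite{At74}. An embedding argument was used by Boutet de Monvel \cite{Bo} to prove that the logarithmic trace of a Szeg\H{o} projector vanishes. The number $R(U)$ is the pairing of a cyclic $1$-cocycle with odd $K$-theory, in the sense of Connes \cite{Co}. For circle actions, the oscillatory integrals of Step 1 were expanded by Delarue and Ramacher \cite{DR}.

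Section \ref{sec:alg} contains the facts on semiclassical operators that we need. Section \ref{sec:exp} carries out Step 1, and Section \ref{sec:K} proves Theorem \ref{thm:R}. In Section \ref{sec:res}, we deduce Theorem \ref{thm:res}. Theorem \ref{thm:main} and Corollary \ref{cor:fol} are proved in Section \ref{sec:proof}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Semiclassical operators and group actions}\label{sec:alg}

This section fixes the operator algebra and describes its behavior under free actions. For the semiclassical calculus, we refer to \cite[Chapters 7 and 8]{DS} and \cite[Chapters 4 and 14]{Zw}. In Sections \ref{sec:alg}--\ref{sec:K}, the manifold $M$ is allowed to be noncompact, unless we say otherwise.

\subsection{Operators with compactly supported symbols}\label{sub:alg}

A family $A=(A_h)_{0<h\leq1}$ of operators on sections of $E$ is \emph{residual} if its kernel is smooth and compactly supported on $[0,1]\times M\times M$, and vanishes to infinite order at $h=0$.

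\begin{definition}
Let $\cA(M,E)$ be the space spanned by the residual families and by the families whose kernel, in some chart, is
\begin{equation}\label{eq:kernel}
(2\pi h)^{-n}\chi(x)\chi(y)\int_{\R^n}e^{i\langle x-y,\xi\rangle/h}a(h,x,\xi)\,d\xi .
\end{equation}
Here $\chi$ is a cutoff function, and $a$ is a smooth compactly supported matrix function on $[0,1]\times\R^{2n}$.
\end{definition}

The space $\cA(M,E)$ is an algebra. An element $A$ has a principal symbol $\sigma(A)\in C_c^\infty(T^*M,\mathrm{End}(E))$. It also has a compact wave front set $\WF(A)\subset T^*M$, the support of the Taylor series at $h=0$ of its full symbol. Its trace norm is $\mathcal O(h^{-n})$. The tensor product of two such operators is such an operator on the product manifold.

Put
\begin{equation}
\delta=h\frac{\partial}{\partial h}.
\end{equation}
In \eqref{eq:kernel}, $\delta$ replaces $a$ by $(h\partial_h+\xi\cdot\partial_\xi)a$. Hence $\delta$ is a derivation of $\cA(M,E)$, and $\WF(\delta A)\subset\WF(A)$.

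If $M$ is closed, let $\Psi_h^0$ be the larger algebra defined by symbols of order $0$ which are smooth in $h\in[0,1]$. We will use the following standard facts.
\begin{enumerate}
\item[(S1)] $\cA(M,E)$ is an ideal in $\Psi^0_h$, and $\Psi_h^0$ is stable under entire functions.
\item[(S2)] If $f\in C_c^\infty(\R)$, then $f(h^2\Delta)\in\cA(M,E)$. Its principal symbol is $f(|\xi|^2)$, and its wave front set is contained in $\{|\xi|^2\in\mathrm{supp}f\}$.
\item[(S3)] Let $\Pi$ be a classical operator of order $0$, independent of $h$. If the wave front set of $B\in\Psi_h^0$ misses the zero section, then $\Pi B$ and $B\Pi$ lie in $\Psi_h^0$. Their wave front sets are contained in $\WF(B)$, and the principal symbols multiply.
\end{enumerate}
The smoothness in $h$ in (S3) comes from the identity $\pi_{-j}(x,\xi/h)=h^j\pi_{-j}(x,\xi)$ for the homogeneous terms of the symbol of $\Pi$.

\subsection{Invariant operators and free actions}

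Let $\cA^G(M,E)$ be the subalgebra of invariant elements. By averaging, every invariant compactly supported symbol is the principal symbol of such an element.

Fix an invariant scalar product on $\g$ and an orthonormal basis $(X_j)$. Let $\mathcal L_X$ denote the action of $X\in\g$ on sections, and put
\begin{equation}\label{eq:cas}
C=-\sum_j\mathcal L_{X_j}^2 .
\end{equation}
This operator is invariant and nonnegative. It vanishes on invariant sections, and its principal symbol is $|\mu|^2$.

We say that $A\in\cA^G(M,E)$ is \emph{negligible} if $\WF(A)\cap Z_G(M)=\emptyset$. The negligible operators form an ideal which is stable under $\delta$. If $A$ is negligible, then $h^2C$ is elliptic on $\WF(A)$. So $A=A_1h^2C$ up to a residual family, with $A_1\in\cA(M,E)$. Therefore the restriction of $A$ to invariant sections is $\mathcal O(h^\infty)$ in trace norm.

Let $H$ be another compact Lie group. Assume that $G\times H$ acts on a manifold $P$ and on a bundle $E\to P$, and that $H$ acts freely. Pulling back covectors gives
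\begin{equation}\label{eq:red}
Z_H(P)/H=T^*(P/H),\qquad Z_{G\times H}(P)/H=Z_G(P/H).
\end{equation}
If $A\in\cA^{G\times H}(P,E)$, let $\bar A$ be its restriction to $H$-invariant sections, viewed as sections of $E/H$ over $P/H$.

\begin{lemma}\label{lem:free}
The map $A\mapsto\bar A$ is an algebra homomorphism into $\cA^G(P/H,E/H)$ which commutes with $\delta$. The symbol $\sigma(\bar A)$ is induced by $\sigma(A)|_{Z_H(P)}$, and
\begin{equation}
\Tr_{G\times H}[A]=\Tr_G[\bar A].
\end{equation}
\end{lemma}

\begin{proof}
Only the form of the kernel of $\bar A$ needs a proof. Write locally $P=O\times H$. If $K$ is the kernel of $A$, the kernel of $\bar A$ is $\int_HK((x,1),(y,k))\,dk$. Up to a residual term, we may take $k$ in a chart centered at $1$. Then $K$ has the form \eqref{eq:kernel}, with phase $\langle x-y,\xi\rangle-\langle k,\kappa\rangle$. Stationary phase in $(k,\kappa)$ gives a kernel of the form \eqref{eq:kernel} on $O$, whose principal symbol is the value of $\sigma(A)$ at $\kappa=0$.
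\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Expansion of the invariant trace}\label{sec:exp}

Here we expand $\Tr_G[A_h]$ as $h\to0$. We treat in turn a model integral, tori, and general compact groups.

\subsection{An integral over an orthant}

\begin{lemma}\label{lem:orthant}
Let $\alpha_1,\dots,\alpha_l$ be real linear forms on $\R^k$, and let $b\in C_c^\infty([0,1]\times\R^k\times\R^l)$. Then
\begin{equation}\label{eq:J}
J(h)=\int_{\R^k}\int_{[0,\infty)^l}\exp\Big(\frac ih\sum_{j=1}^ls_j\alpha_j(X)\Big)b(h,X,s)\,ds\,dX
\end{equation}
extends to a smooth function of $h\in[0,1]$.
\end{lemma}

\begin{proof}
Assume first that the $\alpha_j$ are linearly independent, which includes the case $l=0$. Put
\begin{equation}
\hat b(h,\tau,s)=\int_{\R^k}e^{i\sum_j\tau_j\alpha_j(X)}b(h,X,s)\,dX .
\end{equation}
This function and all its derivatives decay rapidly in $\tau\in\R^l$, uniformly in $(h,s)$. The substitution $s=h\tau$ gives
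\begin{equation}
J(h)=h^l\int_{[0,\infty)^l}\hat b(h,\tau,h\tau)\,d\tau ,
\end{equation}
which is smooth on $[0,1]$.

In the remaining case we use induction on $l$. Choose $v\in\R^l$ with $\sum_jv_j\alpha_j=0$ and with at least one positive coordinate. Put
\begin{equation}
b_1(h,X,s)=\int_0^\infty b(h,X,s+tv)\,dt .
\end{equation}
Then $b=-v\cdot\partial_sb_1$. The support of $b_1$ meets the orthant in a compact set, because a positive coordinate of $v$ bounds $t$ there. The phase $\Phi=\sum_js_j\alpha_j(X)$ is constant in the direction $v$. By the divergence theorem,
\begin{equation}
J(h)=\sum_{j=1}^lv_j\int_{\R^k}\int_{\{s\geq0,\ s_j=0\}}e^{i\Phi/h}\,b_1\,ds\,dX .
\end{equation}
After a cutoff outside the orthant, each term has the form \eqref{eq:J} with $l-1$ linear forms.
\end{proof}

\subsection{Localization for a torus}

\begin{proposition}\label{prop:torus}
Let a torus $T$ act on $M$ and $E$. If $A\in\cA(M,E)$ and $f\in C^\infty(T)$, then
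\begin{equation}\label{eq:torus}
h^n\int_Tf(t)\Tr[t^{-1}A_h]\,dt
\end{equation}
extends to a smooth function of $h\in[0,1]$.
\end{proposition}

\begin{proof}
The expression \eqref{eq:torus} is an integral over $(t,x)\in T\times M$ involving the kernel of $A$ at $(tx,x)$. By a partition of unity, we may work near one point $(t_0,x_0)$. If $t_0x_0\neq x_0$, the contribution vanishes to infinite order at $h=0$. So we assume that $t_0$ lies in the stabilizer $S$ of $x_0$.

Write $\kt=\mathfrak s\oplus\mathfrak m$, where $\mathfrak s$ is the Lie algebra of $S$. Let $N$ be the normal space to the orbit at $x_0$, on which $S$ acts orthogonally. We use the coordinates
\begin{equation}
(y,z)\in\mathfrak m\times N\longmapsto e^y\exp_{x_0}(z).
\end{equation}
Since $T$ is abelian, for small $X\in\mathfrak s$ and $Y\in\mathfrak m$ the element $t=t_0e^{X+Y}$ sends $(y,z)$ to $(y+Y,t_0e^Xz)$.

Let $N_0\subset N$ be the fixed space of $t_0$, and let $N_1$ be its orthogonal complement. Both are stable under $S$. In the dual variables $(\eta,\zeta_0,\zeta_1)$, the phase of \eqref{eq:kernel} at $(tx,x)$ is
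\begin{equation}\label{eq:phase}
\langle Y,\eta\rangle+\langle(t_0e^X-1)z_1,\zeta_1\rangle+\langle(e^X-1)z_0,\zeta_0\rangle .
\end{equation}
For small $X$, the map $t_0e^X-1$ is invertible on $N_1$. On $N_0$, we have $e^X-1=\phi(X)X$, where $\phi(X)=\sum_{j\geq0}X^j/(j+1)!$ is invertible. Linear changes of $\zeta_0$ and $\zeta_1$, depending smoothly on $X$, therefore turn \eqref{eq:phase} into
\begin{equation}
\langle Y,\eta\rangle+\langle z_1,\zeta_1\rangle+\langle Xz_0,\zeta_0\rangle .
\end{equation}

The first two terms form a nondegenerate quadratic form. Integrating in their variables produces the factor $h^{\dim\mathfrak m+\dim N_1}$ times
\begin{equation}\label{eq:model}
\int_{\mathfrak s}\int_{N_0\times N_0}e^{i\langle Xz_0,\zeta_0\rangle/h}\,b(h,X,z_0,\zeta_0)\,dz_0\,d\zeta_0\,dX ,
\end{equation}
where $b$ is compactly supported and smooth up to $h=0$.

Put $w=z_0+i\zeta_0\in N_0\otimes\C$. As $X$ is antisymmetric, $2\langle Xz_0,\zeta_0\rangle$ is the value at $w$ of the Hermitian form of $iX$. The operators $iX$, $X\in\mathfrak s$, commute. So in a suitable unitary basis,
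\begin{equation}
\langle Xz_0,\zeta_0\rangle=\sum_j\alpha_j(X)|w_j|^2
\end{equation}
for real linear forms $\alpha_j$. We may now average $b$ over the arguments of the $w_j$. By Schwarz's theorem \cite{Sch}, the average is the restriction of a smooth function of $h$, $X$ and $s_j=|w_j|^2$, which we may take with compact support. In polar coordinates, \eqref{eq:model} has the form \eqref{eq:J}, and Lemma \ref{lem:orthant} applies.
\end{proof}

\subsection{The case of a compact Lie group}\label{sub:general}

Embed $G$ in a unitary group $K$. Let $G\times K$ act on $M\times K$ by $(g,k)(x,u)=(gx,kug^{-1})$. Each of the two factors acts freely, and
\begin{equation}\label{eq:ind}
(M\times K)/K=M,\qquad (M\times K)/G=K\times_GM .
\end{equation}

\begin{proposition}\label{prop:exp}
If $A\in\cA^G(M,E)$, then $h^n\Tr_G[A_h]$ extends to a smooth function of $h\in[0,1]$.
\end{proposition}

\begin{proof}
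The function $g\mapsto\Tr[gA_h]$ is invariant under conjugation. If $G$ is connected, Weyl's integration formula reduces the assertion to Proposition \ref{prop:torus}.

In general, let $\Delta_K$ be a bi-invariant Laplacian on $K$, and take $\chi\in C_c^\infty(\R)$ with $\chi(0)=1$. The operator $A\otimes\chi(h^2\Delta_K)$ is $G\times K$-invariant, and its restriction to $K$-invariant sections is $A$. Let $A_1$ be its restriction to $G$-invariant sections, which is an operator on $K\times_GM$. By Lemma \ref{lem:free}, $\Tr_G[A]=\Tr_K[A_1]$. Since $K$ is connected, this function becomes smooth after multiplication by an integer power of $h$. It is also $\mathcal O(h^{-n})$, so the power $h^n$ suffices.
\end{proof}

\begin{definition}
For $A\in\cA^G(M,E)$, let $c(A)$ be the coefficient of $h^0$ in the expansion of $\Tr_G[A_h]$.
\end{definition}

The functional $c$ is a trace, and it vanishes on negligible operators. Since $\delta h^j=jh^j$, Proposition \ref{prop:exp} gives
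\begin{equation}\label{eq:cdelta}
c(\delta A)=0 .
\end{equation}

On symbols supported in a fixed compact set, the map $A\mapsto h^n\Tr_G[A_h]\in C^\infty([0,1])$ is continuous, by the closed graph theorem. Hence it preserves smooth or holomorphic dependence on parameters.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A vanishing theorem for semiclassical determinants}\label{sec:K}

We now establish the formal properties of $R(U)$, and we use them to prove Theorem \ref{thm:R}.

\subsection{Homotopy invariance}\label{sub:R}

For $\varepsilon>0$, let $\cJ_\varepsilon\subset\cA^G(M,E)$ be the ideal of operators with wave front set in $\{|\mu|>\varepsilon\}$.

Let $U=1+A$ be admissible. The set where $\sigma(U)$ is not invertible is compact and misses $Z_G(M)$. So it misses $\{|\mu|\leq2\varepsilon\}$ for some $\varepsilon>0$. The usual parametrix construction, followed by averaging over $G$, gives $A'\in\cA^G(M,E)$ such that
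\begin{equation}\label{eq:param}
(1+A')(1+A)\equiv(1+A)(1+A')\equiv1\quad\text{mod }\cJ_\varepsilon .
\end{equation}
The operator $1+A'$ is unique up to negligible operators. Inside the functional $c$, we denote it by $U^{-1}$. Set
\begin{equation}\label{eq:defR}
R(U)=c(U^{-1}\delta U).
\end{equation}
On invariant sections, $1+A'$ is the inverse of $U$ up to $\mathcal O(h^\infty)$. Thus \eqref{eq:det} follows from Proposition \ref{prop:exp}, and \eqref{eq:defR} agrees with the definition in the introduction. Clearly $R$ is additive under direct sums, and $R(1)=0$.

\begin{lemma}\label{lem:homotopy}
The number $R$ is constant along a smooth path of admissible operators. In particular, $R(U)$ depends only on $\sigma(U)|_{Z_G(M)}$.
\end{lemma}

\begin{proof}
The parametrices can be chosen to depend smoothly on the parameter $t$. Since $c$ is a trace, \eqref{eq:cdelta} gives
\begin{equation}
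\begin{split}
\partial_t\,c(U^{-1}\delta U)&=c\big(U^{-1}\delta\partial_tU-U^{-1}(\partial_tU)U^{-1}\delta U\big)\\
&=c\big(\delta(U^{-1}\partial_tU)\big)=0 .
\end{split}
\end{equation}
If two admissible operators have the same symbol on $Z_G(M)$, the segment joining them consists of admissible operators.
\end{proof}

\begin{definition}
Let $\cR(G,M)\subset\C$ be the set of the numbers $R(U)$, where $U$ runs over the admissible operators on all $G$-vector bundles over $M$.
\end{definition}

Over a relatively compact invariant open set, a $G$-bundle is a direct summand of a product bundle whose fibre is a representation of $G$ \cite{Se}. We can extend $U$ by the identity on a complementary summand. So product bundles suffice to obtain all of $\cR(G,M)$. For these, we can also extend $U$ by the identity outside an open set. Hence
\begin{equation}\label{eq:open}
\cR(G,M')\subset\cR(G,M)\quad\text{if $M'\subset M$ is open and invariant.}
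\end{equation}

\subsection{Free actions and the Bott element}

\begin{proposition}\label{prop:free}
If $G\times H$ acts on $P$ and $H$ acts freely, then
\begin{equation}
\cR(G\times H,P)=\cR(G,P/H).
\end{equation}
\end{proposition}

\begin{proof}
If $U$ is admissible on $P$, then $\bar U$ is admissible and $R(\bar U)=R(U)$, by \eqref{eq:red} and Lemma \ref{lem:free}.

Conversely, let $U_1$ be admissible on $P/H$. Pull back $\sigma(U_1)-1$ to the closed submanifold $Z_H(P)$, and extend it to an invariant compactly supported symbol on $T^*P$. Quantizing it gives an admissible $U$ on $P$ with $\sigma(\bar U)=\sigma(U_1)$. By Lemma \ref{lem:homotopy}, $R(U)=R(\bar U)=R(U_1)$.
\end{proof}

Let $V$ be an orthogonal representation of $G$ of dimension $k$. Let $\gamma$ be the parity operator on $\Lambda=\Lambda^\bullet V^*\otimes\C$, and put $p=(1-\gamma)/2$.

\begin{lemma}\label{lem:bott}
For every $a>0$, there is $B\in\cA^G(V,\Lambda)$ with $\WF(B)\subset\{|x|^2+|\xi|^2\leq a^2\}$, such that $P=p+B$ is idempotent up to a residual family. Moreover, uniformly in $g\in G$,
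\begin{equation}\label{eq:bott}
\Tr[gB]=1+\mathcal O(h^\infty),\quad\Tr[g\,\delta P]=\mathcal O(h^\infty),\quad\Tr[gP\,\delta P]=\mathcal O(h^\infty).
\end{equation}
\end{lemma}

\begin{proof}
We use the supersymmetric harmonic oscillator
\begin{equation}
Q=h(d+d^*)+x\wedge+\,\iota_x .
\end{equation}
It is invariant and self-adjoint, and it anticommutes with $\gamma$. On forms of degree $q$,
\begin{equation}
Q^2=-h^2\sum_j\partial_j^2+|x|^2+h(2q-k).
\end{equation}
Its kernel is spanned by the invariant function $e^{-|x|^2/2h}$.

Choose a smooth odd function $\vartheta:\R\to\R$ with $\vartheta(t)=\pi$ for $t\geq a$. Put
\begin{equation}
S=\gamma\cos\vartheta(Q)+\sin\vartheta(Q),\qquad P=\frac{1+S}{2}.
\end{equation}
The operator $\gamma$ commutes with $\cos\vartheta(Q)$ and anticommutes with $\sin\vartheta(Q)$. Hence $S^2=1$ and $P^2=P$. We have
\begin{equation}
B=P-p=\frac12\gamma\big(1+\cos\vartheta(Q)\big)+\frac12\sin\vartheta(Q).
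\end{equation}
The functions $1+\cos\vartheta$ and $\sin\vartheta$ are supported in $[-a,a]$. By the functional calculus \cite[Chapter 8]{DS}, $B$ is a semiclassical operator with Schwartz symbol and with the required wave front set.

The term $\sin\vartheta(Q)$ is odd, so it does not contribute to $\Tr[gB]$. In the other term, the nonzero eigenvalues of $Q^2$ on even and odd forms cancel. Thus $\Tr[gB]=1$, and so $\Tr[g\,\delta P]=0$. Differentiating $P^2=P$ gives $P(\delta P)P=0$, so that $\Tr[gP\,\delta P]=0$.

Finally, multiply $B$ on both sides by a radial cutoff function equal to $1$ near $\{|x|\leq a\}$. The result lies in $\cA^G(V,\Lambda)$, and all the above identities persist up to $\mathcal O(h^\infty)$.
\end{proof}

\begin{proposition}\label{prop:bott}
We have $\cR(G,M)\subset\cR(G,M\times V)$.
\end{proposition}

\begin{proof}
Let $U=1+A$ be admissible on $M$, and take $\varepsilon$ and $A'$ as in \eqref{eq:param}. The moment map of $M\times V$ is $\mu+\mu_V$. Choose $a$ in Lemma \ref{lem:bott} so small that $|\mu_V|<\varepsilon$ on $\WF(B)$.

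Let $\cC_0$ be the algebra of elements of $\cA^G(V,\Lambda)$ with wave front set in $\{|\mu_V|<\varepsilon\}$, taken modulo residual families. It is an ideal in $\cC=\cC_0+\C p$. The elements of $\cJ_\varepsilon\otimes\cC_0$ are negligible on $M\times V$, since $\mu+\mu_V\neq0$ on their wave front sets. We may therefore compute in the algebraic tensor product $(\cA^G(M,E)/\cJ_\varepsilon)\otimes\cC$, with a unit adjoined. The trace $c$ of $M\times V$ is defined on its ideal $(\cA^G(M,E)/\cJ_\varepsilon)\otimes\cC_0$.

Put $U_1=1+A\otimes P$ and $U_0=1+A\otimes p$. Their inverses are $1+A'\otimes P$ and $1+A'\otimes p$. Then
\begin{equation}
\begin{split}
U^\sharp&:=U_1U_0^{-1}=1+(A\otimes B)(1+A'\otimes p),\\
(U^\sharp)^{-1}&=1+(1+A\otimes p)(A'\otimes B).
\end{split}
\end{equation}
So the last expression for $U^\sharp$ defines an admissible operator on $M\times V$.

The element $(U^\sharp)^{-1}\delta U^\sharp$ is conjugate, by $U_0$, to
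\begin{equation}\label{eq:sharp}
U_1^{-1}\delta U_1-U_0^{-1}\delta U_0=\big((1+A')\delta A\big)\otimes B+A\otimes\delta P+A'A\otimes P\,\delta P .
\end{equation}
This conjugation does not affect $c$, because $A\otimes p$ and $A'\otimes p$ are bounded invariant operators. For invariant trace class operators $A_1$ and $B_1$, we have
\begin{equation}
\Tr_G[A_1\otimes B_1]=\int_G\Tr[gA_1]\,\Tr[gB_1]\,dg .
\end{equation}
By \eqref{eq:bott}, the invariant trace of the right-hand side of \eqref{eq:sharp} is $\Tr_G[(1+A')\delta A]+\mathcal O(h^\infty)$. Hence $R(U^\sharp)=R(U)$.
\end{proof}

\subsection{Linear actions}

We use equivariant $K$-theory with compact supports \cite{Se}. If $Z$ is a locally compact $G$-space, then $K_G^1(Z)=K^0_G(Z\times\R)$. It is also the group of stable homotopy classes of equivariant maps $u:Z\to\mathrm{GL}(W)$ equal to $1$ outside a compact set. Here $W$ runs over the finite-dimensional representations of $G$.

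We need one result from the computation of the $K$-theory of transversally elliptic symbols, begun by Atiyah \cite[Lecture 7]{At74} and completed by De Concini, Procesi and Vergne \cite{DPV}; see also \cite{Pa}. It states that for a torus $T$ and a finite-dimensional complex representation $V$ of $T$,
\begin{equation}\label{eq:DPV}
K^1_T(Z_T(V))=0 .
\end{equation}
Zero weights are allowed here, by Bott periodicity. The passage from $T$ to $G$ below follows \cite[Lecture 4]{At74}.

\begin{proposition}\label{prop:linear}
Let $G$ be connected, and let $V$ be a finite-dimensional complex representation of $G$. Then $K^1_G(Z_G(V))$ is annihilated by the order $q$ of the Weyl group, and $\cR(G,V)=\{0\}$.
\end{proposition}

\begin{proof}
Let $T$ be a maximal torus, and write $Z_G=Z_G(V)$, $Z_T=Z_T(V)$. Fix an invariant complex structure on $G/T$. On $Z_T$, the moment map is a $T$-equivariant map to $\kt^\perp\simeq\g/\kt$, whose zero set is $Z_G$.

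Let $x\in K^0_G(Z_G\times\R)$. The cone $Z_G\times\R$ is equivariantly contractible. So $x$ is represented by a morphism between two product bundles which is invertible outside a compact set. Extend this morphism $T$-equivariantly to $Z_T\times\R$, and take its tensor product with the Koszul complex $(\Lambda^\bullet(\g/\kt)^*,\iota_\mu)$. The Koszul complex is exact off $Z_G\times\R$, so the product is exact outside a compact set. It defines an element of $K^1_T(Z_T)$, which is zero by \eqref{eq:DPV}.

Restricting this element to $Z_G$, we get
\begin{equation}\label{eq:euler}
x\cdot\sum_j(-1)^j\Lambda^j(\g/\kt)^*=0\quad\text{in }K_T^1(Z_G)=K^1_G(G/T\times Z_G).
\end{equation}
Apply the direct image along $G/T$ defined by the Dolbeault complex \cite{At68}, which is linear over $K_G^\bullet(Z_G)$. It sends the alternating sum in \eqref{eq:euler} to $\sum_j(-1)^j\chi(G/T,\Omega^j)=q$. Hence $qx=0$.

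Now let $U$ be admissible on a product bundle over $V$, and put $u=\sigma(U)|_{Z_G}$. After adding an identity block, $u^{\oplus q}$ is homotopic to $1$ through equivariant invertible maps equal to $1$ outside a fixed compact set. Extend this homotopy to a matrix function on $[0,1]\times T^*V$ equal to $1$ outside a compact set. Approximate the extension uniformly by a smooth function, and average over $G$. If the approximation is close enough, quantization gives a smooth path of admissible operators. Its endpoints are joined to $U^{\oplus q}\oplus1$ and to $1$ by segments of admissible operators. By Lemma \ref{lem:homotopy}, $qR(U)=0$.
\end{proof}

\subsection{A proof of Theorem \ref{thm:R}}

Let $M$ be closed. Embed $G$ in a unitary group $K$, and put $M_1=K\times_GM$. Applying Proposition \ref{prop:free} to the two quotients in \eqref{eq:ind} gives
\begin{equation}
\cR(G,M)=\cR(K,M_1).
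\end{equation}

By the Mostow-Palais theorem, $M_1$ embeds equivariantly in a unitary representation $V$ of $K$. Let $N$ be the normal bundle, of real rank $k$. We identify it with an invariant tubular neighborhood of $M_1$. Let $F$ be its bundle of orthonormal frames. The group $K\times\mathrm O(k)$ acts on $F$, and it acts on $\R^k$ through its second factor. The action of $\mathrm O(k)$ on $F$ is free, and
\begin{equation}
F/\mathrm O(k)=M_1,\qquad(F\times\R^k)/\mathrm O(k)=N .
\end{equation}
By Propositions \ref{prop:free} and \ref{prop:bott}, and by \eqref{eq:open},
\begin{equation}
\begin{split}
\cR(K,M_1)=\cR(K\times\mathrm O(k),F)&\subset\cR(K\times\mathrm O(k),F\times\R^k)\\
&=\cR(K,N)\subset\cR(K,V).
\end{split}
\end{equation}
The last set is $\{0\}$ by Proposition \ref{prop:linear}. This proves Theorem \ref{thm:R}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The residue of an invariant projection}\label{sec:res}

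From now on $M$ is closed. The two subsections below prove the two parts of Theorem \ref{thm:res}.

\subsection{Mellin transform}

Let $A$ be an invariant classical operator of order $0$, and let $f\in C_c^\infty((0,\infty))$. By (S2) and (S3), $Af(h^2\Delta)\in\cA^G(M,E)$. Put
\begin{equation}
m_f(s)=\int_0^\infty f(h^2)h^{s-1}dh .
\end{equation}
This is an entire function. For $\Re(s)>n$, the spectral theorem gives
\begin{equation}\label{eq:mellin}
m_f(s)\,\Tr_G[A\Delta^{-s/2}]=\int_0^\infty\Tr_G[Af(h^2\Delta)]\,h^{s-1}dh .
\end{equation}
Since $\Delta\geq1$, the integrand vanishes for large $h$. By Proposition \ref{prop:exp}, the right-hand side extends meromorphically to $\C$, with at most simple poles at the integers $j\leq n$. Its residue at $0$ is $c(Af(h^2\Delta))$.

If $A=A(w)$ depends holomorphically on $w$, so do the coefficients and the remainders of the expansion, by the end of Subsection \ref{sub:general}. So we may put $w=s$ in \eqref{eq:mellin}. For any given point of $\C$, we can choose $f$ such that $m_f$ does not vanish there. This proves Part (1) of Theorem \ref{thm:res}, together with the formula
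\begin{equation}\label{eq:resc}
m_f(0)\,\res_G(A)=c\big(Af(h^2\Delta)\big).
\end{equation}

\subsection{An admissible operator attached to a projection}

Let $\Pi$ be as in Part (2) of Theorem \ref{thm:res}. Choose a smooth function $\theta$ on $\R$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
\begin{equation}
\Theta=\theta(h^2\Delta),\qquad T=\Pi\Theta\Pi,\qquad Y=T(\Theta-1)\Pi .
\end{equation}
Since $\Delta$ is positive, (S2) shows that $\Theta-1\in\cA^G(M,E)$. The wave front set of $\Theta$ misses the zero section. By (S1) and (S3), $T\in\Psi_h^0$ and $Y\in\cA^G(M,E)$. On $\cH$ we have $\Pi^2=\Pi$, so that $Y=T^2-T$ there.

Let $\varphi$ be the entire function defined by $e^{2\pi iz}=1+\varphi(z)(z^2-z)$. Set
\begin{equation}
U=1+\varphi(T)Y .
\end{equation}
By (S1), $U-1\in\cA^G(M,E)$. By construction,
\begin{equation}\label{eq:Uexp}
U|_{\cH}=\exp(2\pi iT)|_{\cH}.
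\end{equation}
The symbol $\sigma(U)$ equals $1$ near the zero section. On the rest of $Z_G(M)$, the symbol of $\Pi$ is idempotent, so that $\sigma(U)=\exp(2\pi i\sigma(T))$. Thus $U$ is admissible.

We have $\delta\Theta=f(h^2\Delta)$ with $f(t)=2t\theta'(t)$, and $m_f(0)=1$. In particular, $\delta T$ is of trace class. By \eqref{eq:Uexp} and Duhamel's formula,
\begin{equation}
\Tr\big[(U|_\cH)^{-1}\delta U|_\cH\big]=2\pi i\,\Tr_G[\delta T]=2\pi i\,\Tr_G\big[\Pi f(h^2\Delta)\big].
\end{equation}
Take the coefficient of $h^0$ on both sides. By \eqref{eq:resc}, we get
\begin{equation}
R(U)=2\pi i\,\res_G(\Pi).
\end{equation}
The left-hand side is zero by Theorem \ref{thm:R}. This proves Theorem \ref{thm:res}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A proof of Theorem \ref{thm:main}}\label{sec:proof}

It remains to express the spectral projections of $D_\rho$ by pseudodifferential operators on $M$. We then treat foliations.

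\subsection{Transversally elliptic operators}

Replacing $E$ by $E\otimes V_\rho^*$, we may assume that $\rho$ is trivial. With $C$ as in \eqref{eq:cas}, put
\begin{equation}
L_0=D^2+C\Delta^{r-1}.
\end{equation}
Since $C$ commutes with $\Delta$, this is a nonnegative invariant classical operator of order $2r$. Its principal symbol is $\sigma(D)^2+|\mu|^2|\xi|^{2r-2}$, which is positive definite by transversal ellipticity. So $L_0$ is elliptic.

On invariant sections, $L_0=D^2$. Hence $D$ preserves the eigenspaces of $L_0$ in $\cH$, which are finite-dimensional. It follows that $\cH$ has an orthonormal basis of smooth eigenvectors of $D$.

Let $\Pi_0$ be the orthogonal projection onto $\ker L_0$. It is invariant and smoothing. Set
\begin{equation}
L=L_0+\Pi_0,\qquad S=DL^{-1/2},\qquad A(s)=SL^{-s/2r}\Delta^{s/2}.
\end{equation}
By Seeley's theorem on complex powers \cite{See}, $A(s)$ is a holomorphic family of invariant classical operators of order $0$, and $A(0)=S$. On $\cH$, the operator $S$ is the sign of $D$, with the value $0$ on the kernel. Therefore, for $\Re(s)>n$,
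\begin{equation}
\eta_\rho(D,s/r)=\Tr_G[A(s)\Delta^{-s/2}].
\end{equation}
Part (1) of Theorem \ref{thm:res} gives the meromorphic extension and the assertion on the poles. It also shows that
\begin{equation}\label{eq:reseta}
\mathrm{Res}_{s=0}\,\eta_\rho(D,s)=\frac1r\res_G(S).
\end{equation}

Put $\Pi=(1+S+\Pi_0)/2$. On $\cH$, this is the spectral projection of $D$ for the interval $[0,\infty)$. On $Z_G(M)$ outside the zero section, its principal symbol is the positive spectral projection of $\sigma(D)$. So Part (2) of Theorem \ref{thm:res} applies both to $\Pi$ and to $1-\Pi$. Since $\res_G$ vanishes on smoothing operators,
\begin{equation}
\res_G(S)=\res_G(\Pi)-\res_G(1-\Pi)=0 .
\end{equation}
Together with \eqref{eq:reseta}, this proves Theorem \ref{thm:main}. \qed

\subsection{Riemannian foliations}

Let $\mathcal F$ be a Riemannian foliation of codimension $q$ on a closed manifold $M$ with a bundle-like metric. Let $E$ be a foliated Hermitian Clifford module over the normal bundle, with a compatible basic connection. Let $D_b$ be the associated basic Dirac operator. It includes the usual mean curvature term, which makes it symmetric on the space $C_b^\infty(M,E)$ of basic sections.

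We use the following reduction, which rests on Molino's structure theory. It is due to El Kacimi-Alaoui \cite{EK}; see \cite{BKR2} for Dirac operators. The leaf closures of the lifted foliation on the transverse orthonormal frame bundle are the fibres of a map onto a closed $\mathrm O(q)$-manifold $W$. There are an equivariant Hermitian bundle $\mathcal E\to W$ and an isomorphism
\begin{equation}\label{eq:molino}
C_b^\infty(M,E)\simeq C^\infty(W,\mathcal E)^{\mathrm O(q)}
\end{equation}
which preserves the $L^2$ scalar products. Under \eqref{eq:molino}, $D_b$ is the restriction of an invariant first-order differential operator $D'$ on $\mathcal E$. On $Z_{\mathrm O(q)}(W)$, the principal symbol of $D'$ is induced by Clifford multiplication. There it is Hermitian, and it is invertible outside the zero section.

\begin{proof}[Proof of Corollary \ref{cor:fol}]
Put $D=(D'+D'^*)/2$. This operator is invariant and formally self-adjoint. It has the same symbol as $D'$ on $Z_{\mathrm O(q)}(W)$, so it is transversally elliptic. Since $D_b$ is symmetric, $D$ and $D'$ agree on invariant sections. Hence the eta function of $D_b$ is $\eta_\rho(D,s)$ for the trivial representation $\rho$ of $\mathrm O(q)$, and Theorem \ref{thm:main} applies.
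\end{proof}

\end{document}
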